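# Non-uniqueness for the Maxwell–Stefan diffusion system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that entropy weak solutions of the classical Maxwell–Stefan system, with constant, symmetric, positive friction coefficients, are not unique. For every number $n\ge 8$ of species there is an open set of coefficients and strictly positive step initial data for which at least three solutions exist. On an initial time interval these solutions are smooth for $t>0$, stay uniformly away from vacuum, and satisfy the entropy equality.

## 1. Introduction

The Maxwell–Stefan equations for the molar fractions $c_1,\dots,c_n$ of an ideal mixture are
$$
\partial_tc_i+\operatorname{div}J_i=0,\qquad -\nabla c_i=\sum_{j}f_{ij}(c_jJ_i-c_iJ_j),\qquad \sum_iJ_i=0, \tag{1.1}
$$
with constants $f_{ij}=f_{ji}>0$. The diagonal entries $f_{ii}$ play no role. On a bounded domain $\Omega$ we impose the no-flux condition.

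As in [11, 13], an *entropy weak solution* is a weak solution with $c_i\ge0$, $\sum c_i=1$ and $\sqrt{c_i}\in L^2_{\rm loc}([0,\infty);H^1(\Omega))$ that satisfies
$$
\mathcal H(c(t))+\frac12\int_0^t\!\!\int_\Omega\sum_{i,j}f_{ij}c_ic_j\Big|\frac{J_i}{c_i}-\frac{J_j}{c_j}\Big|^2\le \mathcal H(c^0),
\qquad \mathcal H(c)=\sum_i\int_\Omega c_i\log c_i. \tag{1.2}
$$

### Previous results

Maximal regularity gives unique local strong solutions for smooth data (Bothe [3]; Herberg, Meyries, Prüss and Wilke [10]). Piasecki, Shibata and Zatorska [15] developed the linear theory needed for compressible mixtures with arbitrarily many species. Jüngel and Stelzer [13] constructed global entropy weak solutions for all measurable data with values in the simplex.

Whether these weak solutions are unique has remained open; the problem is described as "basically unsolved" in [11]. The strongest positive results are the following.

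- Weak–strong uniqueness holds (Huo, Jüngel and Tzavaras [11]; improved by Geltner, Heitzinger and Jüngel [8]).
- Weak solutions with bounded fluxes are unique (Georgiadis, Kim and Tzavaras [9]).
- All weak solutions satisfy (1.2) with equality (Berselli, Georgiadis and Tzavaras [2]).
- Strong solutions are global for three species, and for additive and affine Darken coefficients (Bothe [4]).

Mielke and Schindler [14] studied existence and uniqueness of similarity profiles for diffusion systems with a monotone structure. Non-uniqueness was recently shown for hyperbolic–parabolic population models with external drifts and segregated data [5, 7]. Those models are degenerate, whereas (1.1) is uniformly parabolic along the solutions constructed here.

### New results

Let $\Delta=\{c\in\mathbb R^n:c_i>0,\ \sum c_i=1\}$. For $c^\pm\in\Delta$ let $c^0(x)=c^\pm$ for $\pm x_1>0$. This is the *diffusion couple*: two uniform mixtures placed in contact.

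**Theorem 1.** *For every $n\ge8$ there is a nonempty open set of triples $(f,c^-,c^+)$ for which (1.1) on $\mathbb R$ has at least three distinct self-similar solutions with initial datum $c^0$. Each is a smooth function of $x/\sqrt t$ with values in a compact subset of $\Delta$, and converges to $c^\pm$ at a Gaussian rate.*

**Theorem 2.** *Let $(f,c^-,c^+)$ be as in Theorem 1. Let $\Omega=(-1,1)$, or $\Omega=(-1,1)\times\Omega'$ with $\Omega'\subset\mathbb R^{d-1}$ a bounded Lipschitz domain. Then the no-flux problem for (1.1) has at least three global entropy weak solutions with initial datum $c^0$. For some $T>0$ they are smooth on $\overline\Omega\times(0,T]$, are bounded below there by a positive constant, and satisfy (1.2) with equality on $[0,T]$. They differ pairwise at all sufficiently small $t>0$.*

In particular, no rule for selecting weak solutions can depend continuously on the data in $L^1$. Indeed, restart the three solutions at a time $s>0$. The restarted solutions are unique up to time $T-s$ by weak–strong uniqueness [11], and their initial data all converge to $c^0$ as $s\to0$.

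The friction coefficients in our examples have very large ratios. We make no claim about $n\le7$, or about global regularity for smooth data.

### Method

Seeking several forward self-similar solutions with the same datum is a strategy familiar from the work of Jia and Šverák [12] on the Navier–Stokes equations.

Section 2 shows that the profile problem has topological degree one. Section 3 studies a pair of scalar equations whose solutions lie near an explicit S-shaped curve. Section 4 realizes this pair as a singular limit of Maxwell–Stefan mixtures. The degree then forces a solution on each of the three branches of the curve (Section 5). Section 6 localizes the solutions to bounded domains.

## 2. Self-similar profiles

Let $E=\{z\in\mathbb R^n:\sum z_i=0\}$, and put
$$
(M(c)z)_i=\sum_jf_{ij}(c_jz_i-c_iz_j),\qquad W(p,q)=pq'-qp'.
$$
A *profile* with end states $c^\pm\in\Delta$ is a solution $P:\mathbb R\to\mathbb R^n$ of
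$$
P_i''=W(P_i,Q_i),\qquad Q_i=\sum_jf_{ij}P_j, \tag{2.1}
$$
such that $\sum P_i(y)=y$, $P'(y)\in\Delta$, and $P'(\pm\infty)=c^\pm$.

With $F=yP'-P\in E$, equation (2.1) gives
$$
P''=-M(P')F,\qquad F'=-yM(P')F. \tag{2.2}
$$
Hence $c=P'(y)$ and $J=(2t)^{-1/2}F(y)$, with $y=x/\sqrt{2t}$, solve (1.1) with datum $c^0$.

**Lemma 3.** *Let $f_*=\min_{i\ne j}f_{ij}$. If $P$ solves (2.1), $\sum P_i=y$, and $P'\ge0$ between $0$ and $y$, then $|F(y)|_1\le|F(0)|_1e^{-f_*y^2/2}$.*

*Proof.* Write $c=P'$ and $s_i=\operatorname{sgn}F_i$. Since $\sum c_i=1$, $\sum F_i=0$, and $f$ is symmetric,
$$
\sum_is_i(M(c)F)_i=f_*|F|_1+\sum_{i\neq j}(f_{ij}-f_*)(c_j|F_i|-c_is_iF_j)\ge f_*|F|_1 .
$$
Apply this in (2.2). ∎

Consequently, for a profile, $P-c^\pm y$ and all its derivatives decay at a Gaussian rate as $y\to\pm\infty$. In particular $P'$ determines $P$.

The next estimate is uniform in the coefficients. It will control the singular limit in Section 4.

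**Lemma 4.** *Let $p$ be a positive multiple of a component $P_i$ of a profile, and let $Q=Q_i$. Put $k^\pm=p'(\pm\infty)/Q'(\pm\infty)$, $k=\max k^\pm$, and $\sigma(\xi)=k^\pm\xi$ for $\pm\xi\ge0$. Then*
$$
|p-\sigma(Q)|^2\le k\,m,\qquad m=\min\{\sup p',\ k\sup Q'\}.
$$

*Proof.* Use $\xi=Q(y)$ as the independent variable, and set $\Psi=\frac12\big(p'+\xi(p-\sigma(\xi))\big)$. The equation gives $(p'+Qp)'=2pQ'$. Hence
$$
\Psi_\xi=p-\sigma(\xi),\qquad \Psi_{\xi\xi}=p'/Q'-\sigma_\xi\ge-k .
$$
At a critical point of $\Psi$ we have $2\Psi=p'$. At a local maximum we also have $p'\le kQ'$. As $\xi\to\pm\infty$, $2\Psi\to p'(\pm\infty)=k^\pm Q'(\pm\infty)$. Therefore $0\le2\Psi\le m$.

Now take $h=\Psi_\xi(\xi)/k$ in the inequality $\Psi(\xi+h)\ge\Psi(\xi)+h\Psi_\xi(\xi)-kh^2/2$. ∎

Let $\mathcal O_f\subset E\times\Delta$ be the set of initial values $(P(0),P'(0))$ of profiles. Let $\mathcal S_f:\mathcal O_f\to\Delta\times\Delta$ assign the end states. Both spaces have dimension $2n-2$.

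**Lemma 5.** *The set $\{(f,z):z\in\mathcal O_f\}$ is open, and the map $(f,z)\mapsto(f,\mathcal S_f(z))$ is continuous and proper. With a suitable orientation, the Brouwer degree $\deg(\mathcal S_f,\mathcal O_f,(c^-,c^+))$ equals $1$ for all $f$ and $c^\pm$.*

*Proof.* Openness and continuity follow from continuous dependence on a large bounded interval, together with Lemma 3 outside it.

For properness, let $(f,c^\pm)$ range over a compact set, and put $\lambda_i=\sum_jf_{ij}c_j^+$. Let $i$ maximize $r=P_i(0)/c_i^+$. If $r>0$, then $P_l(0)<0$ for some $l$, so $Q_i(0)\le r(\lambda_i-f_{il}c_l^+)$. Lemma 4 gives
$$
rc_i^+\le rc_i^+(1-f_{il}c_l^+/\lambda_i)+C .
$$
Thus $r$ is bounded, and so is $P(0)\in E$.

Any sequence of such profiles therefore has a subsequence converging to a solution with $P'\ge0$. Lemma 3 shows that the end states pass to the limit. If $P_i'(y_0)=0$, then $P_i''(y_0)=0$, so $P_i(y_0)=0$ by (2.1). Uniqueness for the linear equation $P_i''=W(P_i,Q_i)$ then gives $P_i\equiv0$, which is impossible. Hence the limit is a profile.

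By homotopy invariance [6], the degree is independent of $(f,c^\pm)$. For $f\equiv1$ the equation is $P''=P-yP'$, so
$$
P''=P(0)e^{-y^2/2},\qquad c^\pm=P'(0)\pm\sqrt{\pi/2}\,P(0). \tag{2.3}
$$
In this case $\mathcal S_f$ is an affine bijection onto $\Delta\times\Delta$. ∎

## 3. A reduced problem with hysteresis

Let $\delta>0$ be small, and set
$$
L=\log\frac1\delta,\qquad g=18,\qquad A(s)=\min\{2s,|1-s|\}\quad(s\ge0).
$$
A *reduced solution* with slope $\kappa>0$ is a pair $u,v\in W^{2,\infty}_{\rm loc}(\mathbb R)$ with the following properties. We require $u>0$, $u'>0$, $u'$ bounded, $u(-\infty)=0$, $u(y)/y\to\kappa$ as $y\to+\infty$, and
$$
u''=A(u)'+\delta\big(u-(y+3L)u'\big)+\delta gN,\qquad N(y)=u(y)v'(-y)+u'(y)v(-y). \tag{3.1}
$$
We require the same with $u$ and $v$ interchanged. Note that $N>0$.

The following picture may help, although the proof does not use it. The density $u'$ consists of a cloud of unit mass near $-L$, followed by an almost empty gap that ends near $L$, where the tail of a reservoir begins. The density $v'(-y)$ is arranged in the opposite direction. A force balance fixes the length of each gap. If the other cloud lies inside the gap, it adds drag and the gap is shorter. So two arrangements are consistent: each cloud is inside the other's gap, or each is outside.

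To state this precisely, put $\rho(y)=1-\delta(y+3L)$ and
$$
\Gamma(y)=\int_0^\infty e^{\rho(y)s-\delta s^2/2}\,ds,\qquad \kappa(\theta)=\delta\,\Gamma(L)e^{-\theta}.
$$
Define $\zeta_u$ and $X_u$ by $u(\zeta_u)=1/3$ and $u(X_u)=1$, and likewise for $v$. Set
$$
\tau_u=X_u+\zeta_v,\qquad \tau_v=X_v+\zeta_u .
$$
Let $U$ solve $U'=A(U)$ with $U(0)=1/3$. Thus $U(s)=\frac13e^{2s}$ for $s\le0$ and $U(s)=1-\frac23e^{-s}$ for $s\ge0$. Define
$$
H(\tau)=\int_0^\infty e^{-s}U(s-\tau)\,ds,\qquad
\Lambda(\tau)=\log\Big(2+g\int_{\mathbb R}e^{-|s|}U'(s-\tau)\,ds\Big),
$$
$$
\Theta(\tau)=\tfrac13\big(2\tau+gH(\tau)+2-2g\big)-\Lambda(\tau).
$$
We have $|\Lambda'|\le1$, $H'<0$, and $H'(0)=-1/3$. Hence
$$
\Theta'(0)\le-\tfrac13,\qquad \Theta(\tau)-\tfrac23\tau\ \text{ is bounded}. \tag{3.2}
$$

**Proposition 6.** *Let $I$ be a compact interval. As $\delta\to0$, we have $\Theta(\tau_u)-\theta\to0$ uniformly over all $\theta\in I$ and all reduced solutions with slope $\kappa(\theta)$.*

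*Proof.* Constants in this proof depend only on $I$. We write $X=X_u$ and $\zeta=\zeta_u$. Each estimate for $u$ also holds for $v$.

**Step 0: two identities.** Near $-\infty$ we have $u''\ge2u'$, so $u$ and $u'$ decay exponentially there. Integrating (3.1) gives
$$
u'=A(u)+\delta K,\qquad K(y)=2\int_{-\infty}^yu-(y+3L)u(y)+g\int_{-\infty}^yN. \tag{3.3}
$$
In particular $K(X)=u'(X)/\delta>0$.

Next, $\Gamma'=-\rho\Gamma-1$, so $\Gamma''=\delta\Gamma-\rho\Gamma'$. The function $\Gamma$ is decreasing and log-convex, and $\Gamma\sim1/(\delta y)$ at $+\infty$. Put $\gamma=\Gamma/\Gamma(L)$. Then $-\gamma'/\gamma=\rho+1/\Gamma$ is positive and decreasing. Since $\Gamma\ge e^{1/(4\delta)}$ on $[0,3L]$, it follows that
$$
\begin{aligned}
&\gamma,\ |\gamma'|=(1+o(1))e^{L-y}&&\text{on }[0,3L],\\
&|\gamma'|\le\gamma,\quad \gamma\ge\tfrac12e^{L-y}&&\text{on }[0,\infty).
\end{aligned}\tag{3.4}
$$
For $y>X$, equation (3.1) reads $u''=\rho u'+\delta u+\delta gN$. Hence on $[X,\infty)$,
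$$
Z:=\gamma u+|\gamma'|u'/\delta\quad\text{satisfies}\quad Z'=g|\gamma'|N,\qquad Z(+\infty)=e^{-\theta}. \tag{3.5}
$$

**Step 1: $L-C\le X\le 2L+C$.** By (3.5), $Z\le C$. Thus $\gamma(X)\le C$, which gives $X\ge L-C$. The bound on $Z$ and (3.4) also give
$$
u\le1+Ce^{y-L}\ \text{ on }\mathbb R,\qquad u\le1+C\delta e^{y-L}\ \text{ for }y\le3L. \tag{3.6}
$$

Since $u\le1$ on $[0,1]$, we have $u'\le1$ at some point of that interval. Evaluating (3.3) there gives $\delta\int_{-\infty}^0u\le C$.

By (3.4) and (3.5), $Z'\le g\big(v'(-y)+\delta v(-y)\big)Z$. The coefficient has bounded integral over $[0,\infty)$. Thus $e^{-\theta}\le CZ(X)$, and
$$
1\le C\gamma(X)\big(1+K(X)\big). \tag{3.7}
$$

On $[X-1,X]$ both $u(y)$ and $v(-y)$ are at most $1$. So $u'\le1$ somewhere on this interval, and $u''\le C(1+u'+v'(-y))$ throughout it. Hence $u'(X)\le C$. Now (3.7) gives $\gamma(X)\ge\delta/C$, so $X\le2L+C$.

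**Step 2: $X=L+O(1)$ and $\zeta=-L+O(1)$.** By (3.3), $u'\ge A(u)-\delta(y+3L)u$. Since $\zeta<X\le3L$, this implies
$$
u(y)\le e^{3(y-\zeta)/2}\quad(y\le\zeta),\qquad \int_\zeta^X(1-u)\le1+C\delta L^2. \tag{3.8}
$$
Consequently
$$
K(X)=X-2\zeta-3L+g\int_{-\infty}^XN+O(1). \tag{3.9}
$$
Integration by parts gives
$$
\int_{-\infty}^XN=2\int_{-\infty}^Xv(-y)u'(y)\,dy-v(-X). \tag{3.10}
$$

Suppose $\zeta\ge-L$. Then (3.6) gives $v(-y)\le1+Ce^{\zeta-y}$, so (3.10) is bounded, by (3.8). Since $K(X)>0$, (3.9) yields $2\zeta\le X-3L+C$, and therefore
$$
X-\zeta\ge2L-C. \tag{3.11}
$$
If instead $\zeta<-L$, then (3.11) follows from Step 1.

Let $y_0=\max\{\zeta,-X_v\}$, and choose $y_1\in[y_0,y_0+1]$ with $u'(y_1)\le1$. Then $2L-C\le X-y_1\le5L$. On $[y_1,X]$ we have $1/3\le u\le1$ and $v(-y)\le1$, so
$$
u''=-\big(1+O(\delta L)\big)u'+\delta u\big(1+gv'(-y)\big).
$$
Variation of constants, with $e^{-2L}=\delta^2$, gives
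$$
K(X)=O(\delta)+(1+o(1))\int_{y_1}^Xe^{y-X}u(y)\big(1+gv'(-y)\big)\,dy\le C. \tag{3.12}
$$
Now (3.7) gives $X\le L+C$, and (3.11) gives $\zeta\le-L+C$. Finally (3.9) and $N>0$ give $\zeta\ge-L-C$.

**Step 3: the limit.** It suffices to consider sequences $\delta\to0$ along which $\theta$ converges and
$$
X_u-L\to x_u,\qquad \zeta_u+L\to-\xi_u,\qquad X_v-L\to x_v,\qquad \zeta_v+L\to-\xi_v .
$$
We keep the names $\theta,\tau_u,\tau_v$ for the limits. Thus $\tau_u=x_u-\xi_v$ and $\tau_v=x_v-\xi_u$.

By Step 2 we now always have $v(-y)\le 1+Ce^{\zeta-y}$, so (3.10) is bounded. Hence $|K|\le CL$ on $[-2L,X]$. By (3.3), $u(\zeta+\cdot)\to U$ in $C^1_{\rm loc}$, and
$$
\int_\zeta^X(1-u)=\int_\zeta^X(u'-\delta K)\to\tfrac23 .
$$
By (3.8), $\int_{-\infty}^\zeta u\to1/6$. Monotonicity and (3.6) show that $u(L+\cdot)\to1$ locally uniformly. The same statements hold for $v$.

The probability measures $u'\,dy$ on $(-\infty,X]$ are tight around $\zeta$, and $v(-y)\to1$ for $y-\zeta$ bounded. The left tails are controlled by (3.8) and $v(-y)\le1+Ce^{\zeta-y}$. Thus (3.10) tends to $2-U(-\tau_u)$.

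Computing $\lim K(X)$ first from (3.3) and then from (3.12), we obtain
$$
\lim K(X)=x_u+2\xi_u-1+g\big(2-U(-\tau_u)\big)=1+g\int_0^\infty e^{-s}U'(s-\tau_u)\,ds .
$$
After an integration by parts this becomes
$$
x_u+2\xi_u=2-2g+gH(\tau_u). \tag{3.13}
$$

Next we pass to the limit in $e^{-\theta}=Z(X)+g\int_X^\infty|\gamma'|N$. Since $|\gamma'|u'\le C\delta$ and $\int_X^\infty v(-y)\,dy\le C$, the term $u'(y)v(-y)$ in $N$ contributes $o(1)$. The function $(|\gamma'|u)(X+s)$ is bounded and converges locally uniformly to $e^{-x_u-s}$. The measures $v'(-X-s)\,ds$ on $s\ge0$ are tight. Therefore
$$
e^{x_u-\theta}=1+\lim K(X)+g\int_0^\infty e^{-s}U'(-s-\tau_u)\,ds,
$$
that is, $x_u=\theta+\Lambda(\tau_u)$. Likewise $x_v=\theta+\Lambda(\tau_v)$.

Insert these relations and $\xi_u=x_v-\tau_v$ into (3.13):
$$
3\theta=2\tau_v+gH(\tau_u)-\Lambda(\tau_u)-2\Lambda(\tau_v)+2-2g .
$$
The same identity holds with $u$ and $v$ interchanged. Subtracting the two shows that the strictly increasing function $2\tau-gH(\tau)-\Lambda(\tau)$ has the same value at $\tau_u$ and $\tau_v$. Hence $\tau_u=\tau_v$ and $\theta=\Theta(\tau_u)$. ∎

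## 4. Realization by a Maxwell–Stefan mixture

In this section $\delta$ is fixed, $\kappa$ ranges over a compact subset of $(0,\infty)$, and $\varepsilon\to0$. Constants may depend on $n$, $\delta$ and this compact set, but not on $\varepsilon$.

Species $1,\dots,n-2$ are dilute, and species $n-1,n$ are carriers. Species $1$ and $4$ will produce $u$ and $v$. Each drags two companions, $2,3$ and $5,6$ respectively, which produce the nonlinearity $A$. Species $7,\dots,n-2$, if present, are inert.

Put $w=\varepsilon^5$ and $\mu=\varepsilon^4/(2\pi)$. Define a symmetric matrix $h$ and a vector $\beta$, indexed by the dilute species, whose only nonzero entries (up to symmetry) are
$$
h_{12}=h_{13}=h_{45}=h_{46}=\frac1\varepsilon,\qquad h_{14}=\delta g,
$$
$$
\beta_1=-\beta_4=1+3\delta L,\qquad \beta_2=-\beta_5=-\frac1{3\varepsilon},\qquad \beta_3=-\beta_6=-\frac1\varepsilon .
$$
The friction coefficients are, for $i,j\le n-2$ and $l,l'\in\{n-1,n\}$,
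$$
f_{ij}=\delta+\frac{h_{ij}}w,\qquad f_{i,n-1}=\delta+\varepsilon^2\beta_i,\qquad f_{i,n}=\delta-\varepsilon^2\beta_i,\qquad f_{ll'}=\mu . \tag{4.1}
$$
They are positive for small $\varepsilon$ and do not depend on $\kappa$.

The end states of the dilute species are $c_i^\pm=wa_i^\pm$, where
$$
(a_1^-,a_1^+)=(\sqrt\varepsilon,\kappa),\qquad (a_2^-,a_2^+)=\varepsilon(9\sqrt\varepsilon,\varepsilon),\qquad (a_3^-,a_3^+)=\varepsilon(\varepsilon,2\kappa). \tag{4.2}
$$
We set $a_{i+3}^\pm=a_i^\mp$ for $i\le3$, and $a_i^\pm=1$ for the inert species. The carrier states are fixed by $\sum c_i^\pm=1$ and $c_{n-1}^\pm-c_n^\pm=\pm\frac12$.

This problem is invariant under the *mirror symmetry* $P_i(y)\mapsto-P_{i^*}(-y)$, where $i\mapsto i^*$ is the permutation $(1\,4)(2\,5)(3\,6)(n-1\ \,n)$.

**Proposition 7.** *Take any sequence of profiles for (4.1)–(4.2) with $\varepsilon\to0$ and $\kappa\to\kappa_0>0$. Along a subsequence, $P_1(y)/w$ and $-P_4(-y)/w$ converge locally uniformly to a reduced solution $(u,v)$ with slope $\kappa_0$.*

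*Proof.* Put $p_i=P_i/w$ for $i\le n-2$, $b_i=p_i/\varepsilon$ for $i=2,3,5,6$, and $\omega=\varepsilon^2(P_{n-1}-P_n)$. Then $|\omega'|\le\varepsilon^2$, and
$$
p_i''=W(p_i,Q_i),\qquad Q_i=\delta y+\beta_i\omega+\sum_jh_{ij}p_j. \tag{4.3}
$$
For inert species this forces $p_i=y$. With $q_i=\varepsilon Q_i$ we have
$$
Q_1=\delta y+\beta_1\omega+b_2+b_3+\delta gp_4,\qquad q_2=p_1-\tfrac13\omega+\varepsilon\delta y,\qquad q_3=p_1-\omega+\varepsilon\delta y .
$$

Let $\Pi=1+\sup_y\sum_{i\le n-2}p_i'$, so that $\Pi\le1+1/w$. Apply Lemma 4, using the first entry of the minimum for $p_1$ and the second for $p_2$ and $p_3$. This gives
$$
p_1=\sigma_1(Q_1)+O(\sqrt\Pi),\qquad b_i=\sigma_i(q_i)+O(\sqrt{\varepsilon\Pi})\quad(i=2,3). \tag{4.4}
$$
Each $\sigma_i$ vanishes at $0$ and is linear on both half-lines. By (4.2), their (left, right) slopes are, up to $o(1)$,
$$
\sigma_1:\ (0,k),\qquad \sigma_2:\ (9,0),\qquad \sigma_3:\ (0,2),\qquad\text{where } k=\frac{\kappa_0}{2\kappa_0+\delta}<\frac12 .
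$$
The mirror statements hold for species $4,5,6$.

For a function $\varphi$ write $\tilde\varphi(y)=\varphi(y)-\varphi'(\pm\infty)y$ for $\pm y\ge0$. All such functions below are bounded by Lemma 3. Put $R=\sqrt\Pi+\|\tilde\omega\|_\infty$.

**Step 1: $\tilde p_1$, $\tilde p_4$ and the $\tilde b_i$ are $O(R)$.** First work at $y=0$, and let $m=|p_1|+|p_4|$ there. Write $\mathcal E$ for any quantity of size $o(1)m+O(R)$. By (4.4),
$$
p_1=k(Q_1)_++\mathcal E,\qquad b_2\le\mathcal E,\qquad b_3\le2(p_1)_++\mathcal E .
$$
Thus $p_1\ge-|\mathcal E|$ and, by symmetry, $p_4\le|\mathcal E|$. It follows that $Q_1\le2(p_1)_++\mathcal E$. Since $2k<1$, we get $p_1=\mathcal E$, and likewise $p_4=\mathcal E$. Hence $m\le CR$.

The arguments $Q_1,q_2,q_3$ in (4.4), and their mirror counterparts, are increasing and are $O(R)$ at $0$. On $y\ge0$ we may therefore replace each $\sigma_i$ by its right linear branch, at a cost $O(R)$. The linear parts $\varphi'(+\infty)y$ satisfy the resulting relations exactly. Subtracting them gives, for $y\ge0$,
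$$
|\tilde b_i|\le C(|\tilde p_1|+|\tilde p_4|+R),\qquad |\tilde p_4|\le o(1)(|\tilde p_1|+|\tilde p_4|)+CR,
$$
$$
\tilde p_1=(2k+o(1))\tilde p_1+O(|\tilde p_4|+R).
$$
This proves the claim on $y\ge0$. The mirror symmetry gives it on $y\le0$.

**Step 2: the carriers.** For $l\in\{n-1,n\}$,
$$
Q_l=\mu y+w\sum_{i\le n-2}(f_{il}-\mu)p_i,\qquad Q_l'\ge\mu . \tag{4.5}
$$
Lemma 4 and Step 1 give
$$
|\tilde P_l|\le\mu^{-1/2}+C\mu^{-1}wR. \tag{4.6}
$$
Hence $\|\tilde\omega\|_\infty\le C+C\varepsilon^3R$. It follows that $R\le C\sqrt\Pi$. Since $\Pi\le1+\varepsilon^{-5}$, we also get $|\omega(0)|\le C$.

**Step 3: $\Pi\le C$.** Let $S=\sum p_i$ and $B=\sum\beta_ip_i$, summed over the dilute species. Both have bounded end slopes, and $|\tilde S|+|\tilde B|\le C\sqrt\Pi$. When we sum (4.3), the terms containing $h$ cancel by symmetry:
$$
S''=\delta(S-yS')+B\omega'-\omega B' .
$$
We have $|B'|\le C\Pi/\varepsilon$ and $|\omega-\omega(0)|\le\varepsilon^2|y|$. So $G=S'+\omega(0)\tilde B$ satisfies
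$$
|G'+\delta yG|\le C(1+|y|)(\sqrt\Pi+\varepsilon\Pi).
$$
By the mean value theorem for $S$, we have $|G|\le C\sqrt\Pi$ at some point of $[0,1]$. The integrating factor $e^{\delta y^2/2}$ then gives $|G|\le C(\sqrt\Pi+\varepsilon\Pi)$ on $\mathbb R$. Thus $\Pi\le C(\sqrt\Pi+\varepsilon\Pi)$, and $\Pi\le C$ for small $\varepsilon$.

**Step 4: $\omega\to1$ locally uniformly.** For a carrier $l$ put
$$
\hat P_l(z)=\mu^{1/2}P_l(\mu^{-1/2}z),\qquad \hat Q_l(z)=\mu^{-1/2}Q_l(\mu^{-1/2}z).
$$
Then $\hat P_l''=W(\hat P_l,\hat Q_l)$. Since $w/\mu\to0$, (4.5) shows that $\hat Q_l\to z$ in $C^1_{\rm loc}$. By (4.6), $\hat P_l$ stays within a bounded distance of its linear asymptotes.

Every limit of $\hat P_{n-1}-\hat P_n$ therefore solves $\varphi''=\varphi-z\varphi'$ with end slopes $\pm\frac12$. By (2.3), $\varphi(0)=(2\pi)^{-1/2}$. Since $\varepsilon^2\mu^{-1/2}=\sqrt{2\pi}$, we get $\omega(0)\to1$. The claim follows from $|\omega'|\le\varepsilon^2$.

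**Step 5: the limit equation.** Along a subsequence, $p_1(y)\to u(y)$ and $-p_4(-y)\to v(y)$ locally uniformly. The limits are Lipschitz and nondecreasing, and they differ from $\kappa_0y_+$ by bounded functions. By (4.4), $Q_1$ converges locally uniformly to
$$
Q=1+\delta(y+3L)-9(\tfrac13-u)_++2(u-1)_+-\delta g\,v(-y).
$$
This function is Lipschitz, and $Q'\ge\delta$. The equation $p_1''=(p_1Q_1)'-2Q_1p_1'$ passes to the limit in distributions. Hence $u\in W^{2,\infty}_{\rm loc}$ and $u''=W(u,Q)$.

Let $\Phi=\frac12(u'+Qu)$, so that $\Phi'=uQ'$. As $y\to-\infty$, the quotient $\Phi/Q$ tends to $u(-\infty)/2$ by the first formula and to $u(-\infty)$ by the second. Thus $u(-\infty)=0$ and $u\ge0$. Uniqueness for the linear equation gives $u>0$. Then $e^{\int_0^yQ}u'$ is nonnegative and strictly increasing, so $u'>0$.

Finally,
$$
W\big(u,\ 1-9(\tfrac13-u)_++2(u-1)_+\big)=\big(-1+3\cdot\mathbf 1_{u<1/3}+2\cdot\mathbf 1_{u>1}\big)u'=A(u)'.
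$$
So $u$ solves (3.1). The mirror symmetry gives the same conclusions for $v$. ∎

## 5. Proof of Theorem 1

By (3.2) we can choose $\tau_1<\tau_2$ and $\theta_-<\theta_*<\theta_+$ such that
$$
\Theta(\tau_2)<\theta_*<\Theta(\tau_1),\qquad \theta_-<\inf_{\tau\ge\tau_1}\Theta,\qquad \theta_+>\sup_{\tau\le\tau_2}\Theta .
$$
Let $\eta>0$ be smaller than the gaps in these four inequalities, and let $I=[\theta_-,\theta_+]$. Fix $\delta$ so small that the error in Proposition 6 is at most $\eta/2$.

For a profile $P$ define
$$
\tau(P)=P_1^{-1}(w)-P_4^{-1}(-w/3).
$$
This is a continuous function of $f$ and of the initial values of $P$. Reduced solutions are strictly increasing, so $\tau(P)\to\tau_u$ along the subsequences in Proposition 7.

By compactness we can therefore fix $\varepsilon>0$ with the following property. For every $\theta\in I$, every profile with coefficients (4.1) and end states (4.2) with $\kappa=\kappa(\theta)$ satisfies
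$$
|\Theta(\tau(P))-\theta|<\eta. \tag{5.1}
$$

Consider the disjoint open subsets of $\mathcal O_f$
$$
\mathcal O_1=\{\tau<\tau_1\},\qquad \mathcal O_2=\{\tau_1<\tau<\tau_2\},\qquad \mathcal O_3=\{\tau>\tau_2\}.
$$
By (5.1), all profiles for $\theta=\theta_-$ lie in $\mathcal O_1$, and no profile for $\theta\in[\theta_-,\theta_*]$ has $\tau=\tau_1$. By Lemma 5 and homotopy invariance, $\mathcal S_f$ has degree $1$ on $\mathcal O_1$ at the end states belonging to $\theta_*$.

The same argument on $[\theta_*,\theta_+]$ gives degree $1$ on $\mathcal O_3$. The total degree is $1$, so the degree on $\mathcal O_2$ is $-1$.

By properness, no profile has $\tau\in\{\tau_1,\tau_2\}$ when $(f,c^-,c^+)$ is perturbed slightly. The three degrees are therefore unchanged on a neighbourhood of this triple, and each of the three sets contains a profile. Lemma 3 gives the Gaussian convergence and shows that distinct profiles have distinct derivatives. ∎

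## 6. Proof of Theorem 2

It suffices to treat $\Omega=(-1,1)$, since solutions extend to cylinders as functions of $x_1$ alone.

For $c\in\Delta$ let $\langle z,z'\rangle_c=\sum z_iz_i'/c_i$. The map $M(c)$ is symmetric for this inner product, and
$$
\langle M(c)z,z\rangle_c=\tfrac12\sum_{i,j} f_{ij}c_ic_j(z_i/c_i-z_j/c_j)^2 .
$$
So $M(c)$ is positive definite on $E$. With $D(c)=(M(c)|_E)^{-1}$, the problem reads
$$
c_t=(D(c)c_x)_x,\qquad c_x(\pm1,t)=0. \tag{6.1}
$$

We use Amann's theory of normally elliptic systems [1]. It states that (6.1) generates a continuous local semiflow on $\{c\in H^1(\Omega):c(\overline\Omega)\subset\Delta\}$. Solutions are smooth after the initial time. They continue as long as they stay bounded in $H^1$ with values in a compact subset of $\Delta$.

Let $P$ be any profile with end states $c^\pm$. Choose $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ near $0$, and put
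$$
\bar c(x,t)=\chi(x)P'(x/\sqrt{2t})+(1-\chi(x))c^0(x).
$$
This function is smooth for $t>0$ and takes values in a compact subset of $\Delta$. By Lemma 3, for some $a>0$ and all $t\le1$,
$$
|\bar c_x|^2+|\bar c_{xx}|+|\bar c_t|\le C/t,\qquad |\bar c_t-(D(\bar c)\bar c_x)_x|\le Ce^{-a/t}.
$$

For small $s>0$ let $c^s$ solve (6.1) with $c^s(s)=\bar c(s)$. Put $z=c^s-\bar c$ and
$$
Y(t)=\int_\Omega\big(\langle z_x,z_x\rangle_{\bar c}+t^{-1}|z|^2\big)\,dx .
$$
Then $\|z\|_\infty\le C\sqrt Y$. Suppose that $Y\le Y_0$, where $Y_0$ is a sufficiently small constant. Then $c^s$ stays in a compact subset of $\Delta$, and $\langle D(c^s)\xi,\xi\rangle_{\bar c}\ge\alpha|\xi|^2$ on $E$ for some $\alpha>0$. Moreover,
$$
z_t=D(c^s)z_{xx}+\mathcal R,\qquad |\mathcal R|\le C\big(t^{-1}|z|+t^{-1/2}|z_x|+|z_x|^2+e^{-a/t}\big).
$$

Differentiate $Y$ and integrate by parts, using $z_x(\pm1)=0$:
$$
Y'\le-2\int_\Omega\langle z_{xx},z_t\rangle_{\bar c}\,dx+C(Y/t)^{1/2}\|z_t\|_2+CY/t .
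$$
Now use $\|z_x\|_4^4\le C\|z_x\|_2^3\|z_{xx}\|_2$ and Young's inequality. This gives
$$
Y'+\alpha\|z_{xx}\|_2^2\le C\big(Y/t+e^{-2a/t}\big),
$$
with $C$ independent of $s$. Since $Y(s)=0$,
$$
Y(t)\le C\int_0^t(t/t')^Ce^{-2a/t'}\,dt'\le e^{-a/t}<Y_0\qquad(s\le t\le T)
$$
for some $T>0$ independent of $s$. By continuity, the assumption $Y\le Y_0$ persists, and $c^s$ exists up to time $T$.

The functions $z$, extended by zero to $t<s$, are bounded in
$$
L^\infty(0,T;H^1)\cap L^2(0,T;H^2)\cap H^1(0,T;L^2).
$$
As $s\to0$, a subsequence converges in $L^2(0,T;H^1)$, and in $H^1$ at almost every time. By continuity of the semiflow, the limit $c$ of the $c^s$ is a smooth solution of (6.1) on $(0,T]$. It satisfies
$$
\|c(t)-\bar c(t)\|_{H^1}\le Ce^{-a/(2t)}. \tag{6.2}
$$

Hence $c$ is uniformly positive, $c(t)\to c^0$ in $L^1$ as $t\to0$, and $\|c_x(t)\|_2^2\le Ct^{-1/2}$ is integrable. The weak formulation and the entropy equality hold on $[t',T]$ for every $t'>0$, and they pass to the limit $t'\to0$. After time $T$ we continue $c$ by a global entropy weak solution with datum $c(T)$, which exists by [13].

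Finally, (6.2) gives $c(\sqrt{2t}\,y,t)\to P'(y)$ for every $y$ as $t\to0$. The three profiles of Theorem 1 therefore produce three solutions that differ pairwise at all small positive times. ∎
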